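# Asymptotic stability of the Ginzburg–Landau vortex under the Gross–Pitaevskii flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the degree-one Ginzburg–Landau vortex is asymptotically stable, modulo translation and phase, for the two-dimensional Gross–Pitaevskii equation. The perturbation is only assumed small in the energy space. We assume no symmetry, localization or extra regularity, and we use no spectral hypothesis or numerical computation. We also prove that vortices of every degree are asymptotically stable under co-rotational perturbations.

## 1. Introduction

The Gross–Pitaevskii equation
$$i\Psi_t+\Delta\Psi+(1-|\Psi|^2)\Psi=0,\qquad (t,x)\in\mathbb R\times\mathbb R^2,\tag{1.1}$$
is the Schrödinger flow of the Ginzburg–Landau energy. It has stationary vortices $V_n=\rho_n(r)e^{in\theta}$, with $\rho_n(0)=0$ and $\rho_n(\infty)=1$. Write $V=V_1$ and $\rho=\rho_1$.

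### Previous results

Palacios and Pusateri [PP] describe the nonlinear asymptotic stability of Ginzburg–Landau vortices as a wide open problem. They prove linear decay for co-rotational perturbations under the relativistic flow. For the heat flow, nonlinear decay of such perturbations is due to Weinstein and Xin [WX].

For (1.1), the best nonlinear result is the orbital stability of $V$, proved by Gravejat, Pacherie and Smets [GPS], who pose asymptotic stability as an open question. The linearized flow in the co-rotational class was analysed by Collot, Germain and Pacherie [CGP] and by Lührmann, Schlag and Shahshahani [LSS]. The paper [CGP] excludes embedded eigenvalues in that class, proves linear decay, and announces work on the nonlinear problem. I know of no earlier nonlinear asymptotic stability theorem for a vortex of (1.1), even with symmetry.

For the gauged vortex of the self-dual abelian Higgs model, Lührmann, Palacios, Pusateri, Schlag and Shahshahani [LPPSS] proved asymptotic stability under equivariant perturbations in weighted Sobolev spaces. For dark solitons in one dimension, see [BGS, GS, HM].

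### New results

We use the energy space of [GPS]. Let $H$ be the Hilbert space with norm
$$\|\Psi\|_H^2=\int|\nabla(\Psi\bar V)|^2+(1-\rho^2)|\nabla\Psi|^2 .$$
Set $\mathcal X=\{\Psi\in H:1-|\Psi|^2\in L^2\}$, with distance
$$d_{\mathcal X}(\Psi_1,\Psi_2)=\|\Psi_1-\Psi_2\|_H+\big\||\Psi_1|^2-|\Psi_2|^2\big\|_{L^2}.$$
This space contains $V+H^1$. Each $\Psi_0\in\mathcal X$ gives a unique global solution $\Psi\in C(\mathbb R,\Psi_0+H^1)$ [GPS, Proposition 3].

**Theorem 1.** *There is $\delta_0>0$ with the following property. If $\Psi_0\in\mathcal X$ and $\delta=d_{\mathcal X}(\Psi_0,V)\le\delta_0$, then there are $C^1$ functions $z:\mathbb R\to\mathbb R^2$ and $\varphi:\mathbb R\to\mathbb R$ such that*
$$\Psi(t,x)=e^{i\varphi(t)}\big(V+\varepsilon(t)\big)(x-z(t))$$
*and the following hold.*

1. *As $t\to\pm\infty$, $\varepsilon(t)\to0$ weakly in $H$ and strongly in $H^s_{\rm loc}$ for every $s<1$. Moreover $\dot z(t)\to0$ and $\dot\varphi(t)\to0$.*
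2. *For every $R$,*
$$\int_{\mathbb R}\Big(|\dot z|^2+|\dot\varphi|^2+\|\varepsilon\|_{H^1(B_R)}^2\Big)dt\le C_R\,\delta^2 .$$
3. *For every $\beta>0$, the function $u=\Psi/V(\cdot-z)$ satisfies*
$$\int_{\mathbb R}\int_{|x-z(t)|>1}\frac{|\nabla u|^2+(1-|u|^2)^2}{|x-z(t)|^{1+\beta}}\,dx\,dt\le C_\beta\,\delta^2 .$$

Conservation of the renormalized energy rules out convergence in $d_{\mathcal X}$, so local convergence is the natural notion here, as in [BGS, GS]. The theorem does not assert that $z(t)$ or $\varphi(t)$ converges.

**Theorem 2.** *Let $n\ge1$ and let $\Psi_0=\psi_0(r)e^{in\theta}$, with $\delta=\|\Psi_0-V_n\|_{H^1}\le\delta_0(n)$. Then the conclusions of Theorem 1 hold for $V_n$, with $z\equiv0$ and with weak convergence in $H^1_{\rm loc}$ in place of $H$.*

### Method

We combine a virial estimate far from the core with a linear estimate near it, a scheme used in one dimension in [KMM, CM]. The linear estimate follows by compactness from a Liouville theorem, which excludes embedded eigenvalues in every angular mode (Section 3).

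The main difficulty is the virial estimate. A bounded Morawetz multiplier controls the energy with weight $r^{-1-\beta}$, but the cubic part of the pressure appears with the larger weight $r^{-1}$. Smallness of the data cannot absorb this term. It also matters dynamically, since (1.1) has travelling waves of arbitrarily small energy [BGSa].

We show that the cubic term and the transverse kinetic energy together are nonnegative on average, up to a power gain. After integration in time, and after removal of the long waves, the stress is an almost divergence-free symmetric tensor on the plane. Up to small errors it has nonnegative trace, and it is nonnegative outside a small set. Lemma 5.2 shows that such a tensor has an almost nonnegative integral.

Throughout, $\delta$ is small, and implicit constants do not depend on the solution.

## 2. Modulation

The vortex $V$ is smooth and $\rho'>0$ on $[0,\infty)$. At infinity, $1-\rho^2=O(r^{-2})$, $\rho'\sim r^{-3}$ and $\rho''=O(r^{-4})$; see [HH, GPS].

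Fix a smooth, radial, nonincreasing cutoff $\chi$, equal to $1$ on $B_1$ and supported in $B_2$. Put $Z_0=iV$, $Z_1=\partial_1V$, $Z_2=\partial_2V$. We use two facts from [GPS].

First, $H$ embeds continuously in $H^1_{\rm loc}$ and in $L^2(\langle x\rangle^{-6}dx)$. Second, by orbital stability (Proposition 4 there, with the modulation of its Section 2.3), there are $C^1$ parameters $z,\varphi$ such that, for all $t$,
$$d_{\mathcal X}(V+\varepsilon,V)\lesssim\delta,\qquad \operatorname{Re}\int\chi\,\varepsilon\bar Z_j=0\quad(j=0,1,2).\tag{2.1}$$

Let $(r,\theta)$ be the polar coordinates of $y=x-z(t)$, and set
$$u=\Psi/V(y)=e^{i\varphi}(1+\varepsilon/V),\qquad \eta=|u|^2-1,\qquad e=|\nabla u|^2+\eta^2 .$$
Since $\varepsilon/V=\rho^{-2}\varepsilon\bar V$, (2.1) gives
$$\|\varepsilon\|^2_{H^1(B_2)}+\int_{r>1}e\lesssim\delta^2.\tag{2.2}$$
For $R\ge2$, the Sobolev and Poincaré inequalities give
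$$\int_{1<r<R}e\lesssim_R\|\varepsilon\|^2_{H^1(B_R)}\lesssim_R\|\varepsilon\|^2_{H^1(B_2)}+\int_{1<r<R}|\nabla u|^2.\tag{2.3}$$

Write $\boldsymbol\varepsilon=(\varepsilon,\bar\varepsilon)$ and $\mathbf Z_j=(Z_j,\bar Z_j)$. Let $\mathcal Z$ be the complex span of the $\mathbf Z_j$. It is annihilated by
$$\mathcal H=\begin{pmatrix}-\Delta+2\rho^2-1&V^2\\-\bar V^2&\Delta-2\rho^2+1\end{pmatrix}.$$
Equation (1.1) becomes
$$i\boldsymbol\varepsilon_t=\mathcal H\boldsymbol\varepsilon+i(-\dot\varphi\mathbf Z_0+\dot z_1\mathbf Z_1+\dot z_2\mathbf Z_2)+(N,-\bar N),\tag{2.4}$$
where $N=\dot\varphi\varepsilon+i\dot z\cdot\nabla\varepsilon+2V|\varepsilon|^2+\bar V\varepsilon^2+|\varepsilon|^2\varepsilon$.

Pair (2.4) with $\chi\mathbf Z_j$. The time derivative drops out by (2.1), and the Gram matrix is invertible. This gives the first bound below, and the second follows from it:
$$|\dot z|+|\dot\varphi|\lesssim\|\varepsilon\|_{L^2(B_2)}\lesssim\delta,\qquad \|N\|_{L^2(B_R)}\lesssim_R\delta\|\varepsilon\|_{H^1(B_R)}.\tag{2.5}$$

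## 3. The linearized operator

Fix $0<\beta<1$. For $\mathbf f=(f_+,f_-)$ put
$$s=f_-/\bar V+f_+/V,\qquad d=f_-/\bar V-f_+/V .$$
For $2\le A\le\infty$ define
$$\|\mathbf f\|_{(A)}^2=\|\mathbf f\|^2_{H^1(B_2)}+\int_{1<r<A}r^{\beta-1}\big(|\nabla s|^2+|\nabla d|^2+|s|^2\big).$$
If $R\le A$, then $\|\mathbf f\|_{H^1(B_R)}\lesssim_R\|\mathbf f\|_{(A)}$.

The pair $(s,d)$ is $(0,-2i)$ for $\mathbf Z_0$ and $2e^{\pm i\theta}(\rho'/\rho,\pm1/r)$ for $\mathbf Z_1\pm i\mathbf Z_2$. So $\|\cdot\|_{(\infty)}$ is finite on $\mathcal Z$.

**Proposition 3.1.** *If $\lambda\in\mathbb R$, $\|\mathbf f\|_{(\infty)}<\infty$ and $(\mathcal H-\lambda)\mathbf f\in\mathcal Z$, then $\mathbf f\in\mathcal Z$. In particular, $\mathcal H$ has no embedded eigenvalues.*

The proof combines an ODE sign argument (compare [CGP, Ki]) with the ground-state representation by the translation mode [dPFK].

*Proof.* Let $(s,d)(r)$ now denote the coefficient of $e^{im\theta}$. Put
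$$\mathcal D=(r\rho^2)^{-1}\partial_r\,r\rho^2\partial_r,\qquad \mu=\lambda-2m/r^2 .$$
The equation for $V$ gives
$$\mathcal Ds=\Big(\frac{m^2}{r^2}+2\rho^2\Big)s+\mu d+d_Z,\qquad \mathcal Dd=\frac{m^2}{r^2}d+\mu s+s_Z,\tag{3.1}$$
where $(s_Z,d_Z)$ is the corresponding coefficient of $(\mathcal H-\lambda)\mathbf f$. Taking real and imaginary parts, we may assume that these functions are real. The system has the symmetry $(\lambda,m,d,s_Z)\mapsto-(\lambda,m,d,s_Z)$.

By hypothesis, $s,s',d',md/r\in L^2((1,\infty),dr)$. By elliptic regularity, $\rho s$ and $\rho d$ are smooth on $[0,\infty)$. They vanish at $0$ unless $|m|=1$.

Suppose for the moment that $m\ge0$ and $s_Z=d_Z=0$. Let $(s_0,d_0)=(\rho'/\rho,1/r)$ if $m=1$, and $(s_0,d_0)=(1,1)$ otherwise. Put
$$S=s/s_0,\qquad D=d/d_0,\qquad \Phi=r\rho^2(s_0^2SS'+d_0^2DD').$$
Then $\Phi(0+)=0$. For $m=1$, the pair $(s_0,d_0)$ solves the homogeneous system with $\lambda=0$. Hence
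$$\frac{\Phi'}{r\rho^2}=\begin{cases}s'^2+d'^2+2\rho^2s^2+\dfrac{m^2}{r^2}(s^2+d^2)+2\mu sd,&m\ne1,\\[2mm] s_0^2S'^2+d_0^2D'^2+s_0d_0\Big(\dfrac2{r^2}(S^2+D^2)+2\mu SD\Big),&m=1.\end{cases}\tag{3.2}$$
In particular, $\Phi'\ge0$ wherever $|\mu|\le2m/r^2$.

*Case $\lambda\ne0$.* Adding an element of $\mathcal Z$ to $\mathbf f$ makes the equation homogeneous. By symmetry, assume $\lambda>0$. Suppose that $(s,d)\ne0$ for some $m$.

The vector $Y=\sqrt r\rho\,(s,d)$ solves
$$Y''=\left[\begin{pmatrix}2&\lambda\\\lambda&0\end{pmatrix}+O(r^{-2})\right]Y .$$
The constant matrix has eigenvalues $\sigma_\pm=1\pm\sqrt{1+\lambda^2}$, with eigenvectors $(\sigma_\pm,\lambda)$. By Levinson's theorem [CL], there is a basis of solutions asymptotic, together with their derivatives, to those of the constant system.

The condition $s\in L^2(dr)$ excludes the growing solution and the oscillating ones. So, after multiplication by a constant,
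$$Y=e^{-\sqrt{\sigma_+}\,r}\big((\sigma_+,\lambda)+o(1)\big).$$
Thus $s,d>0$ and $s',d'<0$ for large $r$. These signs persist on the whole interval $\{\mu\ge0\}$, because there $r\rho^2s'$ and $r\rho^2d'$ are nondecreasing as long as $s,d>0$.

If $m\le0$, that interval is $(0,\infty)$. Then $r\rho^2s'\le-c<0$ near $0$, so $\rho s$ is unbounded. This is a contradiction.

If $m\ge1$, then $\Phi'\ge0$ everywhere. Indeed, $sd>0$ where $\mu\ge0$, and $|\mu|\le2m/r^2$ where $\mu<0$. Moreover $\Phi'>0$ for large $r$. This contradicts $\Phi(0+)=\Phi(\infty)=0$.

*Case $\lambda=0$.* By symmetry, assume $m\ge0$.

If $m=0$, then $s_Z=0$ and $d_Z$ is constant. Regularity at $0$ forces $d$ to be constant. Since $s,s'\in L^2$, testing the first equation against a distant unit bump gives $d_Z=0$. Then $\Phi=r\rho^2ss'\ge0$, so $s^2$ is nondecreasing, and $s=0$.

If $m=1$, then $(s_Z,d_Z)=c(s_0,d_0)$. Integrating the Wronskian identity from $0$ gives
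$$r\rho^2(s_0s'-ss_0'+d_0d'-dd_0')=c\rho^2 .$$
The left side lies in $L^2((1,\infty),dr)$, so $c=0$.

The system is therefore homogeneous for all $m\ge1$. We have $d=O(r^{1/2})$ and $s\to0$ at infinity. The maximum principle applied to the first equation then gives $s=O(r^{-3/2})$. The second equation becomes
$$d''+d'/r-m^2d/r^2=F,\qquad \int_1^\infty r^2|F|\,dr<\infty .$$
Variation of constants gives $d=cr^m+O(1/r)$, and $c=0$ because $d/r\in L^2$.

It follows that $|\Phi|\lesssim|s'|+|d'|+r^{-2}\in L^2(1,\infty)$. Since $\Phi$ is nondecreasing and $\Phi(0+)=0$, we get $\Phi\equiv0$. By (3.2), $(s,d)$ is a multiple of $(s_0,d_0)$ if $m=1$, and it vanishes if $m\ge2$. ∎

**Proposition 3.2.** *For every $R_1\ge2$ and $\kappa>0$ there are $A\in[R_1,\infty)$ and $C$ with the following property. Suppose that $\lambda\in\mathbb R$, $\mathbf f\in H^1(B_A)$, $\int\chi\,\mathbf f\cdot\bar{\mathbf Z}_j=0$ for $j=0,1,2$, and $(\mathcal H-\lambda)\mathbf f=\mathbf Z+\mathbf F$ in $B_A$ with $\mathbf Z\in\mathcal Z$. Then*
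$$\|\mathbf f\|^2_{H^1(B_{R_1})}\le\kappa\|\mathbf f\|^2_{(A)}+C\|\mathbf F\|^2_{L^2(B_A)}.$$

*Proof.* Otherwise there are sequences with
$$\|\mathbf f_n\|_{H^1(B_{R_1})}=1,\qquad \|\mathbf f_n\|_{(n)}^2\le1/\kappa,\qquad \|\mathbf F_n\|_{L^2(B_n)}\to0 .$$
Pairing the equation with $\chi\mathbf Z_j$ bounds its $\mathcal Z$-term by $C\|\mathbf f_n\|_{L^2(B_2)}+o(1)$.

If $\lambda_n$ has a bounded subsequence, elliptic regularity gives a subsequence of $\mathbf f_n$ converging strongly in $H^1_{\rm loc}$. The limit is nonzero, satisfies the orthogonality conditions, and lies in $\mathcal Z$ by Proposition 3.1. This is impossible.

Suppose that $|\lambda_n|\to\infty$. The equation gives $\mathbf f_n\to0$ in $H^{-1}_{\rm loc}$, hence in $L^2_{\rm loc}$. Each component $f_n$ therefore satisfies $(-\Delta\mp\lambda_n)f_n\to0$ in $L^2_{\rm loc}$.

For a real vector field $X\in C_c^\infty$, multiply by $X\cdot\nabla\bar f_n+\frac12(\operatorname{div}X)\bar f_n$, integrate, and take real parts. The term with $\lambda_n$ cancels, leaving
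$$\int\nabla X:\operatorname{Re}(\nabla f_n\otimes\nabla\bar f_n)\to0 .$$
With $X=\chi(x/R)\,x/\langle x\rangle$ we obtain
$$\limsup_n\int_{B_R}\langle x\rangle^{-3}|\nabla f_n|^2\lesssim R^{-1}\limsup_n\int_{B_{2R}}|\nabla f_n|^2\lesssim\kappa^{-1}R^{-\beta}.$$
Letting $R\to\infty$ gives $\mathbf f_n\to0$ in $H^1(B_{R_1})$, a contradiction. ∎

## 4. Conservation laws away from the core

We now work in the variables $(t,x)$. For $r>0$, the function $u$ solves
$$i(u_t+b\cdot\nabla u)+\Delta u=(\eta+g)u+h,\tag{4.1}$$
where $b=2\nabla\theta$ is divergence-free, $g=-\dot z\cdot\nabla\theta$, and
$$h=-2\nabla\log\rho\cdot\nabla u-(1-\rho^2)\eta u+i(\dot z\cdot\nabla\log\rho)u .$$

For $r\ge20$ define the local energies
$$E_0(t,x)=\int_{B(x,10)}e,\qquad E=E_0+r^{-3/2}|\dot z|^2 .$$
Then $E\lesssim\delta^2$ and $\int E_0\,dx\lesssim\delta^2$.

**Notation for errors.** For $l\in\{1,2,\infty\}$, we write $F=O_l(W)$ if $\|F(t)\|_{L^l(B(x,1))}\lesssim W(t,x)$ whenever $r\ge30$. We write $\partial O_l(W)$ for a sum of first spatial derivatives of such fields. Linear and quadratic remainders are denoted by
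$$\mathcal R_1=\partial O_2(E^{1/2})+O_1(E_0+r^{-1}E^{1/2}),\qquad \mathcal R_2=\partial O_1(E)+O_1(r^{-1/4}E).$$
Put $\psi^*(x)=\sup_{B(x,20)}|\psi|$. If $F=O_1(W)$, Fubini's theorem gives $\int|\psi F|\lesssim\int\psi^*W$.

**The phase.** The function $u$ may vanish, so we use the phase of a mollification; compare [Gé]. Fix an even $k_0\in C_c^\infty(B_{1/2})$ with $k_0\ge0$ and $\int k_0=1$, and let $k=k_0*k_0$.

Fix $(t,x)$. By Poincaré's inequality and $||u|-1|\le|\eta|$, there is a constant $c$ with $|c|=1$ and
$$\|u-c\|_{H^1(B(x,10))}+\|k*u-c\|_{C^1(B(x,9))}\lesssim E_0^{1/2}.\tag{4.2}$$
So $k*u$ does not vanish for $r\ge20$. Its winding number on $\{r=20\}$ is $O(\delta)$, hence zero. Therefore $k*u=|k*u|e^{i\Theta}$, where $\Theta$ is real, single-valued, $C^1$ in $t$ and smooth in $x$. We also have
$$g=O_\infty(r^{-1/4}E^{1/2}),\qquad\nabla g=O_\infty(r^{-5/4}E^{1/2}),\qquad h=O_2(r^{-2}E^{1/2}).\tag{4.3}$$

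Define $w=w_1+iw_2$ and $U=U_1+iU_2$ by
$$u=e^{i\Theta}(1+w),\qquad U=e^{-i\Theta}\nabla u=i(1+w)\nabla\Theta+\nabla w .$$
The current, the renormalized momentum and the kinetic stress are
$$j=\operatorname{Im}(\bar u\nabla u),\qquad p=j-\nabla(\Theta+w_2)=\eta\nabla\Theta+\operatorname{Im}(\bar w\nabla w),\qquad G=\operatorname{Re}(U\otimes\bar U).$$
The quadratic and cubic parts of the pressure are
$$\Lambda=-\tfrac12\eta\Theta_t-j\cdot\nabla\Theta,\qquad \mathcal C=\tfrac12(\eta+\Theta_t)|w|^2+\nabla\Theta\cdot\operatorname{Im}(\bar wU).$$
Finally, put $\tilde\eta=k_0*\eta$, $\tilde U=k_0*U$ and $\omega(t,x)=\|w(t)\|_{L^2(B(x,1))}$.

**Lemma 4.1.**

(a) *We have $\nabla\Theta=O_\infty(E_0^{1/2})$ and $\Theta_t=O_\infty(E^{1/2})$. The fields $w,\nabla w,U,\eta$ are $O_2(E_0^{1/2})$. Also $j=O_1(E_0^{1/2})$ and $p,G=O_1(E_0)$.*

(b) *Each of $j-\nabla\Theta$, $U-i\nabla\Theta$ and $\Theta_t+\eta+g$ is of the form $\mathcal R_1$.*

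(c) *We have $\mathcal C=O_1(\omega E_0^{1/2}E^{1/2})$, where $\omega^2\lesssim E_0$ and $\omega(t,x)^2\lesssim\int_{t-1}^{t+1}E(t',x)\,dt'$.*

(d) *In the sense of distributions,*
$$\eta_t+\operatorname{div}(2j+b\eta)=O_1(r^{-2}E^{1/2}),\tag{4.4}$$
$$p_t+\operatorname{div}\big(2G+(\Lambda+\mathcal C)I+\mathcal R_2\big)=O_1(r^{-5/4}E).\tag{4.5}$$

(e) *We have*
$$\Lambda=\tfrac12\tilde\eta^2+|\tilde U_1|^2-|\tilde U_2|^2+O_1(E_0^{3/2})+\mathcal R_2,\qquad E_0(t,x)\lesssim\int_{B(x,11)}\big(|U|^2+\tilde\eta^2\big).$$

*Proof.* (a), (b). For any first derivative, $\partial\Theta=\operatorname{Im}\big((k*\partial u)/(k*u)\big)$. Inserting (4.1)–(4.3) gives
$$\begin{aligned}\nabla\Theta&=k*U_2+O_\infty(E_0),\\ \Theta_t&=\operatorname{div}(k*U_1)-k*\eta-g+O_\infty(E_0+r^{-1}E^{1/2}).\end{aligned}\tag{4.6}$$
Both parts follow from (4.2), (4.6), the definitions, and $k*\eta-\eta=\partial O_2(E^{1/2})$.

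(c) The bound on $\mathcal C$ follows from $\|w\|_{L^4}^2\lesssim\|w\|_{L^2}\|w\|_{H^1}$ on $B(x,1)$. On $B(x,2)$, (4.1) and (4.2) give $\|w\|_{H^1}+\|w_t\|_{H^{-1}}\lesssim E^{1/2}$. Hence $\int\chi(\cdot-x)^2|w|^2$ and its time derivative are both $O(E)$. This gives the bounds on $\omega$.

(d) Let $D=\partial_t+b\cdot\nabla$, and suppose first that $u$ is smooth in $x$. Then $D\eta+2\operatorname{div}j=2\operatorname{Im}(\bar uh)$, which gives (4.4).

For the momentum, start from the identity
$$Dj_i+j_l\partial_ib_l=\partial_i\operatorname{Im}(\bar uDu)+2\operatorname{Im}(\overline{Du}\,\partial_iu).$$
Insert (4.1) in the last term, and use $\operatorname{Im}(\bar uDu)=(1+\eta)D\Theta+Dw_2+\operatorname{Im}(\bar wDw)$. This yields
$$Dp_i+p_l\partial_ib_l+2\partial_lG_{il}+\partial_i\Pi=-\eta\,\partial_ig+2\operatorname{Re}(\bar h\,\partial_iu),\tag{4.7}$$
where
$$\Pi=-\eta(D\Theta+g)-\operatorname{Im}(\bar wDw)-|\nabla u|^2-\tfrac12\eta^2 .$$
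Multiplying (4.1) by $\bar u-e^{-i\Theta}$ and taking real parts gives
$$\operatorname{Im}(\bar wDw)+|\nabla u|^2=-(D\Theta+\eta+g)(w_1+|w|^2)+\nabla\Theta\cdot U_2+\operatorname{div}\operatorname{Re}(\bar wU)-\operatorname{Re}(\bar we^{-i\Theta}h).$$
Since $\eta=2w_1+|w|^2$, we obtain
$$\Pi=-(D\Theta+g)w_1-\nabla\Theta\cdot U_2+\tfrac12\eta|w|^2-\operatorname{div}\operatorname{Re}(\bar wU)+\operatorname{Re}(\bar we^{-i\Theta}h).\tag{4.8}$$
As $j=U_2+\operatorname{Im}(\bar wU)$, this says that $\Pi=\Lambda+\mathcal C+\mathcal R_2$. Now (4.5) follows from (4.7) and (4.3).

The identities (4.7)–(4.8) and the mass identity hold for any $\Theta$, with $h$ defined by (4.1). For general $u$, mollify $u$ in $x$ and keep $\Theta$ fixed. The mollifications converge in $C_tH^1_{\rm loc}$, and the corresponding sources $h$ converge in $C_tL^2_{\rm loc}$. So these identities pass to the limit.

(e) By (4.6),
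$$\Lambda=\tfrac12\eta\,(k*\eta-\operatorname{div}k*U_1)-U_2\cdot k*U_2+O_1(E_0^{3/2})+\mathcal R_2 .$$
The identity
$$F_1(x)F_2(x-\xi)-F_1(x+\xi)F_2(x)=-\xi\cdot\nabla\int_0^1F_1(x+\sigma\xi)F_2(x-\xi+\sigma\xi)\,d\sigma$$
lets us move one factor $k_0*$ across each product, at the cost of $\partial O_1(E)$. Modulo the same kind of error, $-\frac12\tilde\eta\operatorname{div}\tilde U_1$ equals $\frac12\nabla\tilde\eta\cdot\tilde U_1$. Since $\nabla\eta=2U_1+2\operatorname{Re}(\bar wU)$, the first claim follows.

The second claim follows from the embedding $W^{1,1}\subset L^2$:
$$\|\eta-\tilde\eta\|_{L^2(B(x,10))}\lesssim\|\nabla\eta\|_{L^1(B(x,11))}\lesssim\|U\|_{L^2(B(x,11))}.\qquad∎$$

We have $|\tilde U_2|^2\le k_0*|U|^2$, and the cubic terms in (c) and (e) are $O_1(\delta E_0)$. So (e) and Fubini's theorem give, for Lipschitz $\psi\ge0$ supported in $\{r\ge60\}$,
$$\int\psi E_0\le C\int\psi\big(2|\nabla u|^2+\Lambda+2\mathcal C\big)+C\int\big(|\nabla\psi|^*+r^{-1/4}\psi\big)E.\tag{4.9}$$

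## 5. Positivity of the averaged stress

We first show that a point of large amplitude forces a large space-time integral of the energy around it. The proof uses Widman's hole-filling technique [Wi].

**Lemma 5.1.** *There is $\alpha\in(0,1]$ such that, if $R=|x_0-z(t_0)|$ is large and $100\le L\le R/10$, then*
$$\omega(t_0,x_0)^2\lesssim L^{-\alpha}\iint_{Q_L}E,\qquad Q_L=\{|t-t_0|<L,\ |x-x_0|<L\}.$$

*Proof.* Put $M=\iint_{Q_{4L}}E$ and $\Sigma=\iint_{Q_{4L}\setminus Q_L}E$. On $Q_{4L}$ we have $r\approx R$. Take a smooth cutoff $\psi$ at scale $L$, equal to $1$ on $Q_{2L}$ and supported in $Q_{3L}$.

Testing (4.5) with the vector field $(x-x_0)\psi$ gives
$$\iint\psi\big(|\nabla u|^2+\Lambda+\mathcal C\big)=O(\Sigma+R^{-1/4}M).$$

Let $c$ be the mean of $\Theta$ on the connected shell $Q_{4L}\setminus Q_L$. By Poincaré's inequality, $\iint|\Theta-c|^2$ is $O(L^2\Sigma)$ over the shell and $O(L^2M)$ over $Q_{4L}$. Testing (4.4) with $(\Theta-c)\psi$ therefore gives
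$$\iint\psi\Lambda=O(\Sigma+R^{-1}M).$$

By (4.9), $\iint_{Q_L}E_0\lesssim\Sigma+R^{-1/4}M$. Also $\iint_{Q_L}r^{-3/2}|\dot z|^2\lesssim\Sigma$. Thus $M\lesssim\Sigma$ for large $R$, that is,
$$\iint_{Q_L}E\le(1-c_0)\iint_{Q_{4L}}E$$
with an absolute $c_0>0$. Iterate this inequality and apply Lemma 4.1(c). ∎

The next lemma is a quantitative relative of Alberti's rank-one theorem; see [DPR]. Its proof uses the Cordes method for equations in nondivergence form.

**Lemma 5.2.** *Let $1<s<2$ and $0<\kappa<1$. Let $\mathsf S,\mathsf R,\mathsf F,\mathsf h\in L^s$ be compactly supported in an open unit square. Assume that $\mathsf S$ is a symmetric matrix field, $\mathsf h\ge0$, and*
$$\operatorname{div}(\mathsf S+\mathsf R)=\mathsf F .$$
*Suppose that $\operatorname{tr}\mathsf S\ge-\mathsf h$ on a set $K$ with $|K|\le\kappa^4$, and that $\mathsf S\ge-\mathsf hI$ outside $K$. Then, for every unit vector $\xi$,*
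$$\int\mathsf S\xi\cdot\xi\ge-C_s\big(\|\mathsf h\|_s+\|\mathsf R\|_s+\kappa\|\mathsf S\|_s+\kappa\|\mathsf F\|_s\big).$$

*Proof.* Identify the square with $\mathbb R^2/\mathbb Z^2$. We construct a nonnegative symmetric gradient which is close to $2\xi\otimes\xi$ and is a multiple of $I$ on $K$.

Put $J=2\xi\otimes\xi-I$. Let $\mathcal T$ be the Fourier multiplier with symbol $Jn^\perp\cdot n^\perp/|n|^2$ for $n\ne0$, and $0$ for $n=0$. Its norm on $L^2$ is at most $1$. Define
$$F(m)=(1-\kappa)\,1_{K^c}\min(m_+,2).$$
By the contraction principle there is a real $m\in L^2$ with
$$m=1-\mathcal TF(m).$$
Since $\mathcal T$ annihilates constants, $\|m-1\|_2\le(1-\kappa)\|m-1\|_2+|K|^{1/2}$. Hence $\|m-1\|_2\le\kappa$. Since $F(m)$ is bounded, the Calderón–Zygmund inequality gives $\|m\|_{s'}\le C_s$.

We claim that $m\ge0$. Write $F(m)=\mu m$ with $0\le\mu\le1-\kappa$. Choose smooth $\mu_i\to\mu$ almost everywhere, with the same bounds. The unique solutions of $m_i=1-\mathcal T(\mu_im_i)$ satisfy
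$$\|m_i-m\|_2\le\kappa^{-1}\|(\mu_i-\mu)m\|_2\to0 .$$
The equation for $m_i$ says that $m_i$ has mean one and lies in the kernel of the adjoint of the elliptic operator $\mathcal L_i=(I-\mu_iJ):\nabla^2$. By uniqueness, $m_i$ spans that kernel.

If $m_i$ changed sign, some smooth positive function would be orthogonal to it. By the Fredholm alternative there would then be a smooth $f$ with $\mathcal L_if>0$ everywhere. This fails at a maximum of $f$. So $m_i\ge0$, and the claim follows.

Set $\mathsf E=mI+F(m)J$, and let $\mathsf E_0$ be its mean. Since $0\le F(m)\le m$, we have $\mathsf E\ge0$. On $K$ we have $\mathsf E=mI$. Hence
$$\mathsf E:\mathsf S\ge-2m\mathsf h\quad\text{almost everywhere.}$$
Also $\|\mathsf E-2\xi\otimes\xi\|_2\lesssim\kappa$.

By construction, the Fourier coefficients of $\mathsf E$ satisfy $\mathsf E_nn^\perp\cdot n^\perp=0$. So $\mathsf E-\mathsf E_0$ is the symmetric gradient of a periodic vector field $Y$ of mean zero. The Korn and Sobolev inequalities give $\|\nabla Y\|_{s'}\le C_s$ and $\|Y\|_{s'}\le C_s\kappa$. The lemma now follows from
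$$\mathsf E_0:\int\mathsf S=\int\mathsf E:\mathsf S+\int\nabla Y:\mathsf R+\int Y\cdot\mathsf F.\qquad∎$$

Set $\nu=\alpha/16$. Given a large $R$, put
$$\ell=R^{1/2},\qquad L=R^{1/2+\nu}.$$
Let $P$ denote convolution in $x$ with $k_\ell=\ell^{-2}k(\cdot/\ell)$.

**Proposition 5.3.** *Let $R$ be large and $R/4\le|x_0-z(t_0)|\le4R$. Let $\mathcal I\subset[t_0-R/100,t_0+R/100]$ be an interval. Let $\psi\ge0$ be Lipschitz and supported in $\mathcal I\times B(x_0,R/100)$, with $\psi+R|\nabla_{t,x}\psi|\le1$. Then, for every unit vector $\xi$,*
$$\iint\psi\big(2|\partial_\xi u|^2+\mathcal C-2|\partial_\xi P\Theta|^2\big)\ge-CR^{-\nu/2}M,\qquad M=\int_{\mathcal I}\int_{B(x_0,R/50)}E .$$

*Proof.* Let $E_\ell(t,x)$ be the mean of $E$ over $B(x,2\ell)$. The corresponding mean of $E_0$ is $O(\ell^{-2})$. Hence
$$|P\mathcal R_1|+\ell|\nabla P\mathcal R_1|\lesssim\ell^{-1}E_\ell^{1/2},\qquad|P\mathcal R_2|\lesssim R^{-1/4}E_\ell.\tag{5.1}$$

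*Step 1: removal of the long waves.* Put $\eta_\ell=P\eta$ and $v=\nabla P\Theta$. By (4.3), (4.4), (5.1) and Lemma 4.1(b),
$$|\partial_t\eta_\ell+2\operatorname{div}v|+|v_t+\nabla\eta_\ell|\lesssim R^{-1}E_\ell^{1/2}.$$
Since $v$ is a gradient, it follows that
$$\partial_t(\eta_\ell v)+\operatorname{div}\big(2v\otimes v+(\tfrac12\eta_\ell^2-|v|^2)I\big)=O(R^{-1}E_\ell).$$
Define
$$\Gamma=PG-\operatorname{Re}(PU\otimes\overline{PU}),\qquad\Lambda^\sharp=P\Lambda-\tfrac12\eta_\ell^2+|v|^2 .$$
By Jensen's inequality, $\Gamma\ge0$. Also $PU=iv+O(\ell^{-1}E_\ell^{1/2})$. Apply $P$ to (4.5) and subtract the equation for $\eta_\ell v$:
$$\partial_t(Pp-\eta_\ell v)+\operatorname{div}\big(2\Gamma+(P\mathcal C+\Lambda^\sharp)I+O(R^{-1/4}E_\ell)\big)=O(R^{-1}E_\ell).\tag{5.2}$$
All the fields differentiated on the left are $O(E_\ell)$.

*Step 2: two properties of $\Lambda^\sharp$.* We claim that
$$\Lambda^\sharp=\operatorname{div}_{t,x}O(\ell E_\ell)+O(R^{-1/4}E_\ell),\tag{5.3}$$
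$$2\operatorname{tr}\Gamma+2P\mathcal C+\Lambda^\sharp\ge-CR^{-1/4}E_\ell.\tag{5.4}$$

Write $\operatorname{Cov}(F)=P(F\Theta)-PF\,P\Theta$. If $F=O_1(E^{1/2})$, Poincaré's inequality on $B(x,2\ell)$ gives $|\operatorname{Cov}(F)|\lesssim\ell E_\ell$. For the space-time current $\mathbf J=(\eta,2j+b\eta)$ we have
$$\operatorname{div}_{t,x}\operatorname{Cov}(\mathbf J)=\operatorname{Cov}(\operatorname{div}_{t,x}\mathbf J)+P(\mathbf J\cdot\nabla_{t,x}\Theta)-P\mathbf J\cdot P\nabla_{t,x}\Theta .$$
By (4.4), (5.1) and Lemma 4.1(b), the right side is
$$-2P\Lambda+\eta_\ell^2-2|v|^2+O(R^{-1/4}E_\ell).$$
This proves (5.3).

For (5.4), fix $(t,x)$ and define a function of $x'$ by
$$F(x')=|U(x')-PU(x)|^2+\big(\tilde\eta(x')-P\tilde\eta(x)\big)^2 .$$
A bounded translation changes the kernel $k_\ell$ by $O(\ell^{-3})$. Thus
$$P|\tilde U_2|^2\le P|U|^2+C\ell^{-1}E_\ell,\qquad P\tilde\eta=\eta_\ell+O(\ell^{-1}E_\ell^{1/2}).$$
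Lemma 4.1(c),(e) now gives, at the point $x$,
$$2\operatorname{tr}\Gamma+2P\mathcal C+\Lambda^\sharp\ge\tfrac12PF-CP(E_0^{3/2})-CR^{-1/4}E_\ell .$$

Since $|PU|+|P\tilde\eta|\lesssim\ell^{-1}$, Lemma 4.1(e) also gives $E_0(x')\le C\int_{B(x',11)}F+C\ell^{-2}$. Considering which of these two terms is larger, we find
$$E_0(x')^{3/2}\lesssim\delta\int_{B(x',11)}F+\ell^{-1}E_0(x').$$
Hence $P(E_0^{3/2})\lesssim\delta PF+\ell^{-1}E_\ell$ at $x$. This proves (5.4) for small $\delta$.

*Step 3: the exceptional set.* Let $K$ be the set of $x\in B(x_0,R/50)$ such that
$$\int_{|t-t_0|<R/50}\int_{B(x,3L)}E_0>R^{6\nu}.$$
By Chebyshev's inequality and (2.2),
$$|K|\lesssim RL^2R^{-6\nu}=R^{2-4\nu}.$$
If $x\in B(x_0,R/50)\setminus K$, $t\in\mathcal I$ and $|x'-x|<2L$, then Lemma 5.1 gives
$$\omega(t,x')^2\lesssim L^{-\alpha}\big(R^{6\nu}+L^3R^{-3/2}\big)\lesssim R^{-2\nu}.\tag{5.5}$$

*Step 4: integration in time.* For a field $F(t,x)$ put $[F]=k_L*\int\psi F\,dt$. Let
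$$\mathsf S=[2\Gamma+(P\mathcal C)I],\qquad \mathsf h=\big|[\Lambda^\sharp]\big|+CR^{-\nu}[E_\ell].$$
By (5.4), $\operatorname{tr}\mathsf S\ge-\mathsf h$ everywhere. By $\Gamma\ge0$, (5.5) and Lemma 4.1(c), $\mathsf S\ge-\mathsf hI$ outside $K$. Equation (5.2) gives
$$\operatorname{div}(\mathsf S+\mathsf R)=\mathsf F,\qquad\mathsf R=[\Lambda^\sharp I+O(R^{-1/4}E_\ell)],$$
where $\mathsf F$ is the convolution of $k_L$ with a field of $L^1$ norm $O(M/R)$.

In $[\Lambda^\sharp]$, the derivative in (5.3) falls on $k_L$ or on $\psi$. This gains the factor $\ell/L=R^{-\nu}$. Young's inequality therefore gives
$$\|\mathsf S\|_s+R\|\mathsf F\|_s+R^\nu\|\mathsf R\|_s+R^\nu\|\mathsf h\|_s\lesssim L^{-2/s'}M .$$
Rescale space by $R$ and apply Lemma 5.2 with $\kappa=CR^{-\nu}$ and $s'=4/\nu$. We obtain
$$\iint\psi\,(2\Gamma\xi\cdot\xi+P\mathcal C)=\int\mathsf S\xi\cdot\xi\ge-CR^{-\nu}(R/L)^{2/s'}M\ge-CR^{-\nu/2}M .$$
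Finally, $\Gamma\xi\cdot\xi=P|\partial_\xi u|^2-|\partial_\xi P\Theta|^2+O(\ell^{-1}E_\ell)$ and $|P\psi-\psi|\lesssim\ell/R$. The proposition follows. ∎

Let $\widehat F(t,r)$ denote the mean of $F$ on the circle $|y|=r$. Put $\Theta^\circ=\Theta-\widehat\Theta$, $\tau=y^\perp/r$ and $\gamma=\nu/6$.

**Corollary 5.4.** *Let $R$ be large and $T>0$. Let $\psi(r)\ge0$ be supported in $[R/2,2R]$, with $\psi+R|\psi'|\le1$. Then*
$$\int_{-T}^T\!\int\psi\Big(2|\partial_\tau u|^2+\mathcal C-\frac{(\Theta^\circ)^2}{r^2}\Big)\ge-CR^{-\gamma}\Big(R\delta^2+\int_{-T}^T\!\int_{R/4<r<4R}E\Big).$$

*Proof.* Poincaré's inequality on circles gives
$$\int\psi\frac{(\Theta^\circ)^2}{r^2}\le2\int\psi|\partial_\tau P\Theta|^2+2\int\psi\frac{|\Theta-P\Theta|^2}{r^2}.$$
The last term is at most $C\ell^2R^{-2}\int_{R/4<r<4R}E$. So it suffices to treat the integrand $2|\partial_\tau u|^2+\mathcal C-2|\partial_\tau P\Theta|^2$, whose spatial $L^1$ norm is $O(\delta^2)$.

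Let $n=\lceil R^\gamma\rceil$. Replace $1_{[-T,T]}$ by a cutoff supported in $[-T,T]$ with Lipschitz constant $n/R$. This costs $O(R\delta^2/n)$.

Next, take a partition of unity in $\theta$ with $n$ pieces, and replace $\tau$ by a constant vector on each piece. This costs $Cn^{-1}\iint E$.

Finally, take a partition of unity in $(t,x)$ at scale $R/100$. Each resulting test function is $Cn$ times one allowed in Proposition 5.3, with $\mathcal I\subset[-T,T]$. The associated cylinders overlap at most $Cn$ times. So the remaining error is $Cn^2R^{-\nu/2}\iint E\lesssim R^{-\gamma}\iint E$. ∎

## 6. The virial estimate

For $0<\beta\le\gamma/2$, $A\ge1$ and $r\ge1$, set
$$\vartheta=\frac1{1+(r/A)^\beta},\qquad a=r^\beta\vartheta,\qquad q=\frac ar .$$
Then $\frac12\le a\le\min(r^\beta,A^\beta)$ and $\frac12r^{-\beta}\le\vartheta\le1$. Differentiation gives
$$a'=\beta\vartheta q,\qquad rq'=-(1-\beta\vartheta)q,\qquad r^2\Delta q=\big((1-\beta\vartheta)^2-\beta^2\vartheta(1-\vartheta)\big)q .$$
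In particular,
$$q-a'\ge q/2,\qquad 0\le\Delta q\le q/r^2,\qquad(q'/r)'\ge0.\tag{6.1}$$

**Proposition 6.1.** *Assume that $\delta$ is below an absolute constant. There are $R_1\ge2$ and $C$, depending only on $\beta$, such that for all $A\ge1$ and $T>0$,*
$$\int_{-T}^T\!\int_{r>1}a'e\le CA^\beta\delta^2+C\int_{-T}^T\|\varepsilon\|^2_{H^1(B_{R_1})}dt .$$

*Proof.* Fix a large absolute constant $R_*$. Let $0\le\zeta(r)\le1$ be smooth, equal to $0$ for $r\le R_*$ and to $1$ for $r\ge2R_*$. Time integrals run over $[-T,T]$, and all implicit constants are independent of $A$ and $T$. Define
$$W(t)=\int_{r>R_*/8}qr^{-\gamma}E\,dx,\qquad\mathcal E=A^\beta\delta^2+\int W\,dt .$$
The definition of $E$ and the Cauchy–Schwarz inequality give, with integrals over $r>R_*/2$,
$$|\dot z|^2+|\dot z|\int qE_0+|\dot z|\int\frac qrE^{1/2}+\int r^{-2}E^{1/2}(qr^\gamma W)^{1/2}\lesssim W.\tag{6.2}$$
For the second term we used $\int E_0\lesssim1$ and $q\le r^{-\gamma}$.

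The test functions below do not have compact support in $x$. They are justified by inserting $\chi(y/R)$; the bounds given below show that the extra terms vanish as $R\to\infty$.

*Step 1: the momentum identity.* Test (4.5) with $X=\zeta qy$. We have $|X|\le rq\le A^\beta$, $|\nabla X|+r|\nabla^2X|\lesssim q$ and $|X_t|\lesssim|\dot z|q$. Where $\zeta=1$, the radial and angular eigenvalues of $\nabla X$ are $a'$ and $q$. By (6.2),
$$\iint\zeta\Big[a'\big(2|\nabla u|^2+\Lambda+2\mathcal C\big)+(q-a')\big(2|\partial_\tau u|^2+\mathcal C\big)+q\Lambda\Big]=O(\mathcal E).\tag{6.3}$$

Decompose $\zeta(q-a')$ dyadically and apply Corollary 5.4. Since $\sum_Rq(R)R^{1-\gamma}\lesssim A^\beta$, (6.1) gives
$$\iint\zeta(q-a')\big(2|\partial_\tau u|^2+\mathcal C\big)\ge\frac12\iint\zeta q\frac{(\Theta^\circ)^2}{r^2}-C\mathcal E.\tag{6.4}$$

*Step 2: the mass identity.* We prove that
$$\iint\zeta q\Lambda\ge-\frac12\iint\zeta q\frac{(\Theta^\circ)^2}{r^2}-C\mathcal E.\tag{6.5}$$
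The usual multiplier $q\Theta$ is not controlled by the energy in two dimensions. We use instead
$$\Xi=q\Theta^\circ-\int_r^\infty q\,\widehat\Theta'\,dr'=q\Theta+\int_r^\infty q'\,\widehat\Theta\,dr' .$$
Let $D_0=\partial_t+\dot z\cdot\nabla$ be the time derivative at fixed $y$. Then
$$\nabla\Xi=q\nabla\Theta+q'\Theta^\circ\frac yr,\qquad D_0\Xi=qD_0\Theta+\int_r^\infty q'\,\widehat{D_0\Theta}\,dr' .$$
Poincaré's inequality on circles, and Hardy's inequality $\|F\|_{L^2}\le\|rF'\|_{L^2}$ for the radial part, give $\|\zeta\Xi\|_{L^2}\lesssim A^\beta\delta$.

By Lemma 4.1(a) and (2.2),
$$\Theta^\circ=O_\infty\big(r\widehat E_0^{1/2}\big),\qquad\nabla\Theta^\circ=O_\infty\big(E_0^{1/2}+\widehat E_0^{1/2}\big),\qquad r\widehat E_0\lesssim1.\tag{6.6}$$
The functions $\widehat E_0$ and $E_0$ have the same integral against any radial weight. The Cauchy–Schwarz inequality also gives
$$\Xi=O_\infty\big(rq\widehat E_0^{1/2}+(qr^\gamma W)^{1/2}\big).$$

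Test (4.4) with $\zeta\Xi$. The terms at $t=\pm T$ are $O(A^\beta\delta^2)$. The terms containing $b$, $\nabla\zeta$ or the source are $O(\int W\,dt)$, by (6.2) and the bounds above. We obtain
$$2\iint\zeta q\Lambda=\int(J_1+J_2)\,dt+O(\mathcal E),$$
where
$$J_1=\int\zeta q'\Theta^\circ\,(2j-\dot z\eta)\cdot\frac yr\,dx,\qquad J_2=\int\zeta\eta\int_r^\infty q'\,\widehat{D_0\Theta}\,dr'\,dx .$$

In $J_1$, the term with $\dot z$ is $O(|\dot z|\int qE_0)=O(W)$. Write $j=\nabla\Theta+\mathcal R_1$. By (6.6), the remainder contributes $O(\int qr^{-1/2}E)=O(W)$. Integrating by parts and using (6.1), we get
$$J_1=\int\zeta q'\,\partial_r\big((\Theta^\circ)^2\big)+O(W)\ge-\int\zeta q\frac{(\Theta^\circ)^2}{r^2}-CW .$$

For $J_2$, put $m(r)=\frac1{2\pi}\int_{|y|<r}\zeta\eta$ and $\phi=q'm/r$. Fubini's theorem gives $J_2=\int\phi\,D_0\Theta\,dx$. Since $qr^{-\gamma}$ is decreasing, the Cauchy–Schwarz inequality gives
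$$|\phi|\lesssim\min\big(q/r,\ r^{-2}(qr^\gamma W)^{1/2}\big),\qquad|\phi'|\lesssim\frac{|\phi|}r+\frac qr|\widehat\eta|.$$
By Lemma 4.1(b),
$$D_0\Theta=-\zeta\eta-(1-\zeta)\eta-g+\dot z\cdot\nabla\Theta+\mathcal R_1 .$$
The function $g$ has mean zero on circles, so it contributes nothing. By (6.2) and the bounds on $\phi$, every other term except $-\zeta\eta$ contributes $O(W)$. Therefore
$$J_2=-2\pi\int_{R_*}^\infty\frac{q'}r\,mm'\,dr+O(W)=\pi\int_{R_*}^\infty\Big(\frac{q'}r\Big)'m^2\,dr+O(W)\ge-CW .$$
This proves (6.5).

*Step 3: absorption.* Insert (6.4) and (6.5) into (6.3), and apply (4.9) with $\psi=\zeta a'$. This gives
$$\iint\zeta a'E_0\lesssim A^\beta\delta^2+\iint_{r>R_*/8}qr^{-\gamma}E_0+\int|\dot z|^2dt .$$
We have $qr^{-\gamma}\le2\beta^{-1}r^{-\gamma/2}a'$. So the part of the middle term beyond a radius depending only on $\beta$ is absorbed by the left side. By (2.3) and (2.5), the rest of that term, the last term, and $\iint_{1<r<3R_*}a'e$ are all bounded by $C\int\|\varepsilon\|^2_{H^1(B_{R_1})}dt$. ∎

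## 7. Proofs of the theorems

**Proof of Theorem 1.** First take $\beta=\gamma/2$, and let $R_1$ be given by Proposition 6.1. For $A\ge R_1$ put
$$\mathcal A=\int_{-T}^T\|\boldsymbol\varepsilon\|^2_{H^1(B_{R_1})}dt,\qquad\mathcal B=\int_{-T}^T\|\boldsymbol\varepsilon\|^2_{(A)}dt .$$
Both are finite.

For $\mathbf f=\boldsymbol\varepsilon$ we have $|\nabla s|^2+|\nabla d|^2=4|\nabla u|^2$ and $s=\eta-|\varepsilon/V|^2$. Also $a'\ge\frac\beta4r^{\beta-1}$ for $r\le A$, and $\|\varepsilon\|^4_{L^4(B_A)}\le C_A\delta^2\|\boldsymbol\varepsilon\|^2_{(A)}$. Proposition 6.1 therefore gives
$$\mathcal B\le C_1\mathcal A+C_A\delta^2(1+\mathcal B),\tag{7.1}$$
with $C_1$ independent of $A$.

Set $\kappa=1/(2C_1)$ and fix $A$ by Proposition 3.2. Multiply (2.4) by a time cutoff equal to $1$ on $[-T,T]$ and supported in $[-T-1,T+1]$, and take the Fourier transform in $t$. The orthogonality conditions (2.1) hold at each frequency, so Proposition 3.2 applies. Plancherel's theorem, together with (2.2), (2.3) and (2.5), gives
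$$\mathcal A\le\kappa\mathcal B+C\delta^2(1+\mathcal B).\tag{7.2}$$

For small $\delta_0$, (7.1) and (7.2) imply $\mathcal A+\mathcal B\lesssim\delta^2$, uniformly in $T$.

Now apply Proposition 6.1 with $A=1$, for which $a'\approx\beta r^{-1-\beta}$. This gives assertion 3 for $\beta=\gamma/2$, and hence for every larger $\beta$. Assertion 2 follows from (2.3) and (2.5). Applying Proposition 6.1 once more, with $A=1$ and any $\beta<\gamma/2$, completes assertion 3.

By (2.4), $\varepsilon_t$ is bounded in $H^{-1}_{\rm loc}$, while $\varepsilon$ is bounded in $H^1_{\rm loc}$. So for each $R$ the function $t\mapsto\int\chi(y/R)^2|\varepsilon|^2dy$ is Lipschitz. It is also integrable, so it tends to zero as $t\to\pm\infty$.

Interpolation gives convergence in $H^s_{\rm loc}$ for $s<1$. Boundedness in $H$ gives weak convergence in $H$. Finally, (2.5) gives $\dot z,\dot\varphi\to0$. ∎

**Proof of Theorem 2.** By [BS], (1.1) is globally well posed in $V_n+H^1$. With $f=\Psi-V_n$, it conserves the renormalized energy
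$$\frac12\int\big(|\nabla f|^2-(1-\rho_n^2)|f|^2\big)+\frac14\int\big(|\Psi|^2-\rho_n^2\big)^2 .$$
By uniqueness, $u=\Psi/V_n$ remains radial. The equation for $\rho_n$ shows that the first integral equals $\int\rho_n^2|\nabla u|^2$. Hence
$$\int\rho_n^2|\nabla u|^2+\rho_n^4\eta^2\lesssim\delta^2\quad\text{for all }t .$$

It follows that $\big||u(t,2)|-1\big|\lesssim\delta$. Since $\rho_n\approx r^n$ on $B_2$, Hardy's inequality gives $\|\Psi-u(t,2)V_n\|_{H^1(B_2)}\lesssim\delta$. Take $z=0$, and let $\varphi$ be a continuous argument of $\int\chi\bar V_n\Psi$. Then (2.2) holds, as do the orthogonality conditions; those for $j=1,2$ hold by symmetry.

In Section 3, restricted to the co-rotational class, only the mode $m=0$ occurs. For that mode, (3.1) and its analysis are unchanged when $\rho$ is replaced by $\rho_n$. Sections 4–6 apply with $b=2n\nabla\theta$ and $g=0$, since $1-\rho_n^2=O(r^{-2})$ and $\rho_n'=O(r^{-3})$. The proof then ends as for Theorem 1. ∎
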